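# Nonparametric identification of common values in first-price auctions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask whether bids alone determine the primitives of the mineral rights model, the standard model of a first-price auction with a common value. In ranks, the equilibrium condition is a linear equation in the quantile function of the value, and its coefficients can be recovered from the copula of bids. With four or more bidders, this gives identification for a generic signal distribution. It also identifies every structure in which an unknown transformation of the signal equals an unknown function of the value plus log-concave noise. Competing structures need not share these properties. We give versions for fewer bidders, show by example that identification is not universal, and study when variation in the number of bidders separates common from private components.

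**JEL Classification:** C14, C57, D44

## 1 Introduction

Bidders for an oil lease compete for an object whose value is the same for all of them and known to none. The standard description of such a sale is the mineral rights model (Wilson, 1977; Milgrom and Weber, 1982), in which each bidder sees a conditionally independent signal of the value. To measure the winner's curse, the bidders' rents or the effect of a reserve price, one needs the joint distribution of the value and the signals.

Since Laffont and Vuong (1996), this distribution has generally been regarded as unidentified from bids; see Athey and Haile (2002, 2007) and Perrigne and Vuong (2019). Signals can be relabeled without changing bids. A bid reveals only the expected value conditional on a tie for the highest signal, and the same bids can be explained by affiliated private values. Applied work has therefore used parametric forms (Paarsch, 1992; Bajari and Hortaçsu, 2003), ex post values (Hendricks, Pinkse and Porter, 2003) or bidder-specific shifters (Somaini, 2020).

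These arguments leave the basic question unanswered: *can two mineral rights models that differ by more than the labels of the signals generate the same bids?* To our knowledge, the answer has been known only for special families. We show that they can, but that such cases are exceptional.

Our starting point is an idea of Andreyanov and Franguridi (2021). Under independent private values, they pass from levels to ranks and observe that bids and counterfactuals become *linear functionals of the value quantile function* $v$. In particular, $Q+Aq=v$, where $Q$ is the bid quantile function, $q=Q'$, and $A$ is known (see also Gimenes and Guerre, 2022). We apply the same change of variables to both the signals and the common value. The equation survives, with $v$ replaced by a weighted average of $v$. The weights and $A$ depend only on the copula of the value and a signal, which can be learned from the dependence among bids. A nonlinear problem in two unknown functions thus splits into a moment problem and a linear equation.

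We obtain four results for an auction with $M$ bidders.

1. If $M\ge4$, every structure with additive log-concave noise is identified. The units of the signal, its dependence on the value, the noise distribution and the value distribution are all unknown, and competing structures need not be additive. If the value shifts the upper tail or the upper endpoint of the signal, $M\ge3$ is enough.
2. If $M\ge4$, a generic smooth signal distribution gives identification for every value distribution. For $M=2$ and $M=3$, generic identification holds within a class of competitors specified below.
3. For every $M$, there are two structures with the same bids and different bidder rents.
4. Two auction sizes, one of them at least four, generically separate additive common and private components. Unrestricted payoffs are identified if and only if the reciprocals of the observed sizes have an infinite sum.

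The closest earlier results restrict the true and the competing structures alike. Li, Perrigne and Vuong (2000) assume multiplicative noise together with a log-linear form for the expected value given a tie. Février (2008) takes the signal density to be a fixed function truncated at a point that moves with the value. D'Haultfœuille and Février (2015) identify mixtures from three measurements with moving supports; as we recall it, a chapter of D'Haultfœuille (2009) applies this approach to common value auctions. Our moving-endpoint case should be read as a variant of their work. The main advances here are to cover signals with a fixed support, without log-linearity, and to leave the competitors unrestricted.

We also draw on work on latent variables. Recovering a latent state from three measurements under completeness is due to Hu and Schennach (2008), and Hu, McAdams and Shum (2013) use it for private value auctions. Theorem 1(i) is a version of their result. For finite mixtures, Vandermeulen and Scott (2019) show that a fourth measurement removes the restriction on competitors. Theorem 1(ii) extends this to a continuum of states, by an argument akin to the flat extensions of Curto and Fialkow (1996). Completeness of location families is studied by Mattner (1993). Its genericity in other settings is studied by Chen, Chernozhukov, Lee and Newey (2014) and Andrews (2017).

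Section 2 writes the model in ranks. Section 3 treats the value quantile function, and Section 4 adds private components. Section 5 discusses practical matters and Section 6 concludes. All proofs are in the Appendix.

## 2 Framework

### 2.1 Baseline model

There are $M\ge2$ risk-neutral bidders and no reserve price. The object is worth $V$ to each of them. Given $V$, the signals $X_1,\dots,X_M$ are independent with a common density.

Since the units of a signal are arbitrary, we replace $X_i$ by its rank $U_i$, which is uniform on $[0,1]$. We also write $V=v(W)$, where $W$ is uniform and $v$ is the *value quantile function*. Let $f(u|w)$ and $F(u|w)$ be the density and CDF of $U_i$ given $W=w$. A *structure* is a pair $(f,v)$ with the following properties.

**Assumption 1 (Structure).**

1. The marginals of $f$ are uniform, and $f(u'|w')f(u|w)\ge f(u'|w)f(u|w')$ for $u<u'$ and $w<w'$.
2. The function $v$ is nondecreasing and integrable, and $v(w)=v(w')$ whenever $F(\cdot|w)=F(\cdot|w')$.
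3. For every compact $I\subset(0,1)$, we have $\int_0^1\int_I(1+|v(w)|)f(u|w)^2\,du\,dw<\infty$.

The first part is the monotone likelihood ratio property (MLRP). The last clause of the second part is a normalization: if two states generate the same signals, only their average value matters to bidders. The value may be discrete or unbounded, and no smoothness is required.

By an *equilibrium* we mean a symmetric Bayes–Nash equilibrium in which a bidder of rank $u$ bids $Q(u)$, with $Q$ strictly increasing. Then $Q$ is the bid quantile function, and $q=Q'$ exists almost everywhere. Define
$$
k(u,w)=f(u|w)^2F(u|w)^{M-2},
$$
$$
A(u)=\frac{\int f(u|w)F(u|w)^{M-1}dw}{(M-1)\int k(u,w)\,dw},\qquad
\xi(u)=\frac{\int k(u,w)v(w)\,dw}{\int k(u,w)\,dw}.
$$
Thus $\xi(u)$ is the expected value given that the two highest ranks both equal $u$.

**Proposition 1 (Equilibrium in ranks).** *Under Assumption 1, every equilibrium satisfies*
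$$
Q(u)+A(u)q(u)=\xi(u)\quad\text{for almost every }u. \tag{1}
$$

For the negative results we also use Theorem 14 of Milgrom and Weber (1982). It states that, with affiliated signals and monotone payoffs, the strategy
$$
Q(u)=\int_0^u\xi(z)\,dL(z|u),\qquad L(z|u)=\exp\Big(-\int_z^u\frac{dt}{A(t)}\Big), \tag{2}
$$
is a symmetric equilibrium. We apply it only with bounded payoffs, positive densities that are continuous in the signal, and strictly increasing $\xi$. The strategy (2) depends on the structure only through $A$ and $\xi$.

### 2.2 Counterfactuals

Table 1 lists the usual targets. Here $u^*$ is the rank below which a counterfactual reserve price excludes bidders. The formulas for that case are those of Milgrom and Weber (1982), written in ranks.

| Target | Quantile form |
|---|---|
| Expected value given all signals | $\int v(w)\prod_i f(u_i\mid w)\,dw\big/\int\prod_i f(u_i\mid w)\,dw$ |
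| Reserve price $r(u^*)$ | $\int v(w)(fF^{M-1})(u^*\mid w)\,dw\big/\int (fF^{M-1})(u^*\mid w)\,dw$ |
| Winner's curse at rank $u$ | $\int v(w)f(u\mid w)\,dw-r(u)$ |
| Bid $Q(u\mid u^*)$ | $r(u^*)L(u^*\mid u)+\int_{u^*}^u\xi(z)\,dL(z\mid u)$ |
| Total surplus $TS$ | $\int v(w)\big(1-F(u^*\mid w)^M\big)dw$ |
| Revenue $RE$ | $M\int_{u^*}^1Q(u\mid u^*)\int (fF^{M-1})(u\mid w)\,dw\,du$ |
| Bidder's surplus | $(TS-RE)/M$ |

*Table 1: Counterfactuals in the mineral rights model.*

Each entry is linear in $v$, with weights that depend only on $f$. Identifying $(f,v)$ therefore identifies all of them, for any counterfactual number of bidders.

### 2.3 Data generating process

The researcher knows the joint distribution of the $M$ bids and nothing else. Since $U_i$ is also the rank of the $i$-th bid, this amounts to knowing $Q$ and the joint distribution of $(U_1,\dots,U_M)$.

Two structures are *observationally equivalent* if they have equilibria with the same distribution of bids. A structure is *identified* if no other structure satisfying Assumption 1 is observationally equivalent to it. Functions that agree almost everywhere are treated as equal.

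## 3 Identification of value quantiles

### 3.1 The two inversions

Let $m(w)=\int uf(u|w)\,du$. By MLRP, $F(u|w)$ is nonincreasing in $w$. Hence $m$ is nondecreasing, and $m(w)=m(w')$ if and only if $F(\cdot|w)=F(\cdot|w')$. In particular, $v$ is a function of $m$. Let $\mathcal H\subset L^2[0,1]$ be the space of square-integrable functions of $m$.

We first recover $f$ from the ranks and then solve (1) for $v$. Each step needs an injectivity condition. Both conditions are verified in Sections 3.2 and 3.3.

**Assumption 2 (Completeness of signals).** If $g\in\mathcal H$ and $\int f(u|w)g(w)\,dw=0$ for almost every $u$, then $g=0$.

**Assumption 3 (Completeness of ties).** If $g$ is an integrable function of $m$ and $\int k(u,w)g(w)\,dw=0$ for almost every $u$, then $g=0$.

We call a structure *complete* if it satisfies Assumption 2.

**Theorem 1 (Signal distribution).** *Let $(f,v)$ be a complete structure and let $(\tilde f,\tilde v)$ be any structure.*

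*(i) If they give the same distribution of three ranks and $(\tilde f,\tilde v)$ is complete, then $\tilde f=f$.*

*(ii) If they give the same distribution of four ranks, then $(\tilde f,\tilde v)$ is complete, and hence $\tilde f=f$.*

**Remark 1.** The number four cannot be lowered in part (ii). Take $f(u|w)=1+\theta(w)(2u-1)$. The distribution of three ranks is the same whether $\theta(W)=\pm1/2$ with equal probabilities or $\theta(W)$ is uniform on $[-\sqrt3/2,\sqrt3/2]$. Only the first choice is complete.

**Theorem 2 (Value quantiles).** *Under Assumptions 1, 2 and 3, the structure is identified if $M\ge4$. It is identified among complete structures if $M=3$.*

**Remark 2.** When $M\ge4$, the distribution of bids also determines whether Assumptions 2 and 3 both hold. Theorem 1(ii) settles the first, and the second is then a property of the identified function $f$. This is a statement about the population, and it does not supply a test with power (cf. Canay, Santos and Shaikh, 2013).

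### 3.2 Primitive conditions

Suppose that, in some units, the signal has conditional density $p(x|\theta(w))$ and CDF $P(x|\theta(w))$, where $\theta$ is nondecreasing. The units, $p$ and $\theta$ are all unknown to the researcher. We consider three cases.

**(a) Additive noise.** $p(x|\theta)=\rho(x-\theta)$ for a log-concave density $\rho$.

**(b) Moving tail.** The function $\theta$ is bounded. For some $\varepsilon>0$, some positive function $a$ and some bounded positive function $c$,
$$
p(x|\theta)=a(x)c(\theta)e^{\theta x}\big(1+O(e^{-\varepsilon x})\big),\qquad 1-P(x|\theta)=O(e^{-\varepsilon x})
$$
as $x\to\infty$, uniformly in $\theta$.

**(c) Moving endpoint.** The function $\theta$ takes values in a compact interval $\Theta$. On $\mathbb R\times\Theta$, the density $p$ satisfies MLRP and vanishes for $x>\theta$. It is continuous and positive on the strip $\{\theta-\delta\le x\le\theta\}$ for some $\delta>0$.

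Log-concavity in (a) is just MLRP for a location family. This case contains normal, logistic and uniform noise. After taking logarithms, it also contains the lognormal, Weibull and gamma scale families. The distribution of the value is arbitrary.

Case (b) restricts only the highest signals. It contains Pareto-type tails whose index varies with the value. It also contains exponential families with positive density on a right half-line, when $\theta$ stays in a compact subset of the interior of the natural parameter space. Cases (b) and (c) are regular versions of the conditions under which prices aggregate information in Milgrom (1979) and Wilson (1977).

**Theorem 3 (Identification under primitive conditions).** *Let Assumption 1 and one of (a), (b), (c) hold. Then Assumptions 2 and 3 hold. Consequently, the structure is identified if $M\ge4$, and it is identified among complete structures if $M=3$. In cases (b) and (c), it is identified among all structures already for $M=3$.*

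In particular, three bids distinguish any two structures drawn from the union of the three classes.

### 3.3 Generic identification and its limits

Fix an integer $d\ge2$. Let $\mathcal P$ be the set of $p\in C^d([0,1]^2)$ such that
$$
p>0,\qquad \int_0^1p(x|w)\,dx=1,\qquad \partial_x\partial_w\log p>0,
$$
with the $C^d$ topology. Each $p\in\mathcal P$ defines a rank density $f$ with strictly increasing $m$. Together with any nondecreasing integrable $v$, this gives a structure. Likelihood ratios in $\mathcal P$ are bounded, so no signal comes close to revealing the value.

**Theorem 4 (Generic identification).** *There is a dense $G_\delta$ set $\mathcal P_0\subset\mathcal P$ such that, for every $p\in\mathcal P_0$ and every strictly increasing integrable $v$, the structure is*

*(i) identified if $M\ge4$;*

*(ii) identified among complete structures if $M=3$;*

*(iii) identified among complete structures with bounded values if $M=2$ and $v$ is bounded.*

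The set $\mathcal P_0$ cannot be taken open. Polynomials are dense in $\mathcal P$, and for polynomial $p$ the functions $k(u,\cdot)$ span a finite-dimensional space. Some nonzero polynomial $g$ is orthogonal to this space. For small $\lambda$, the quantile functions $w$ and $w+\lambda g(w)$ then lead to the same strategy (2).

One might hope that completeness of signals alone gives identification, or at least identifies the targets in Table 1. Both hopes fail.

**Theorem 5 (Failure of identification).** *For every $M\ge2$, there are two observationally equivalent structures with different expected values and different bidder's surplus. Both are complete, satisfy strict MLRP, and have a value that takes three levels.*

## 4 Identification of private components

Now let the object be worth $y(W,U_i)$ to bidder $i$, where $y$ is bounded and measurable and $f$ is as in Assumption 1. This nests conditionally independent private values and the mineral rights model with bounded values. A single auction size cannot distinguish the two (Laffont and Vuong, 1996). Variation in size is known to provide a test between them (Haile, Hong and Shum, 2003). We ask whether it also determines $y$.

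Suppose that bids are observed for each size $M$ in a set $\mathcal M\subset\{2,3,\dots\}$, and that $(f,y)$ does not depend on $M$. The proof of Proposition 1 holds the bidder's own rank fixed, so it applies unchanged. With subscripts marking the size, it gives
$$
Q_M(u)+A_M(u)q_M(u)=\frac{\int k_M(u,w)y(w,u)\,dw}{\int k_M(u,w)\,dw},\qquad M\in\mathcal M. \tag{3}
$$
These equations are again linear in the unknown payoff.

**Theorem 6 (Common and private components).**

*(i) Let $p\in\mathcal P_0$ and $y(w,u)=v(w)+\pi(u)$. If $\mathcal M$ contains two sizes, one of them at least four, then $(f,y)$ is identified among all pairs with additive payoffs. Thus $v$ and $\pi$ are identified up to a constant.*

*(ii) Let $p\in\mathcal P$, and let $y\in C^1([0,1]^2)$ have positive partial derivatives. Then $(f,y)$ is identified among all pairs if and only if $\sum_{M\in\mathcal M}1/M=\infty$. When the sum is finite, an equivalent pair can be found with the same $f$ and an increasing payoff.*

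Part (ii) needs no completeness. It also shows that, with finitely many sizes, some restriction on payoffs such as the one in part (i) is unavoidable.

## 5 Practical considerations

**A constructive formula.** Equip bounded functions with the form $\langle\varphi,\psi\rangle_*=\mathbb E\,\varphi(U_1)\psi(U_2)$. On the resulting Hilbert space, define $T$ by $\langle T\varphi,\psi\rangle_*=\mathbb E\,\varphi(U_1)\psi(U_2)U_3$. Under Assumption 2, Lemma 1 and (A.1) below show that $T$ is unitarily equivalent to multiplication by $m$, so
$$
\mathbb E\,m(W)^j\varphi(U_1)=\langle T^j1,\varphi\rangle_*,\qquad j\ge0.
$$
These moments determine $f$, and (1) then determines $v$. Both steps have sample analogues. With a continuum of values they are generally ill-posed, and we make no claim about convergence rates.

**Second-price auctions.** In the symmetric equilibrium of Milgrom and Weber (1982), second-price bids satisfy $Q=\xi$. This is (1) with $A=0$, so the results carry over to that equilibrium when $\xi$ is strictly increasing.

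**Auction heterogeneity.** Observed covariates can be conditioned on. Characteristics that bidders see and the researcher does not are excluded, because the method attributes all remaining dependence among bids to the unknown state.

## 6 Conclusion

Written in ranks, the mineral rights model is linear in the value quantile function, with coefficients that the copula of bids can reveal. With four or more bidders, bids alone identify the model generically and under all of the primitive conditions considered here. They do not identify every structure.

Some cases with few bidders remain unresolved. For $M=3$ outside cases (b) and (c), we do not know whether incomplete competitors can be ruled out. For $M=2$, we have only a generic result. Estimation rates, binding reserve prices and asymmetric bidders are left for future work.

# Appendix

## A Identification of value quantiles, proofs

Throughout, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2[0,1]$, except that $\|\gamma\|$ is the total variation of a signed measure $\gamma$. Tildes mark objects of a competing structure.

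### A.1 Proof of Proposition 1

Given $U_i=u$, the state $W$ has density $f(u|\cdot)$. A bidder of rank $u$ who bids $Q(z)$ therefore earns
$$
\Pi(z,u)=\int\big(v(w)-Q(z)\big)F(z|w)^{M-1}f(u|w)\,dw.
$$
Fix a compact interval $I\subset(0,1)$ and put
$$
f^*(u,w)=\sup_{z\in I,\ z\ne u}\frac{|F(z|w)-F(u|w)|}{|z-u|}.
$$
The Hardy–Littlewood maximal inequality gives $\int_If^*(u,w)^2du\le C\int_If(u|w)^2du$. By Cauchy–Schwarz and Assumption 1.3,
$$
\int(1+|v(w)|)f(u|w)f^*(u,w)\,dw<\infty\quad\text{for almost every }u\in I.
$$
By Lebesgue's differentiation theorem and Fubini's theorem, for almost every $u$ we have $\partial_uF(u|w)=f(u|w)$ for almost every $w$. Dominated convergence now shows that, for almost every $u$, the function $\Pi(\cdot,u)$ is differentiable at its maximizer $z=u$. Hence
$$
(M-1)\int\big(v(w)-Q(u)\big)k(u,w)\,dw=q(u)\int f(u|w)F(u|w)^{M-1}dw.
$$
Finally, $F>0$ almost everywhere on $\{f>0\}$, and $\int f(u|w)\,dw=1$. So $0<\int k(u,w)\,dw<\infty$ for almost every $u$, and dividing gives (1). ∎

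### A.2 Proof of Theorem 1

For bounded measurable $\varphi$, let $S\varphi(w)=\int\varphi(u)f(u|w)\,du$. Let $\mathcal R\subset\mathcal H$ be the closure of the range of $S$. We have $S1=1$ and $S(\mathrm{id})=m$. By conditional independence,
$$
\mathbb E\prod_{i=1}^j\varphi_i(U_i)=\int\prod_{i=1}^jS\varphi_i\,dw. \tag{A.1}
$$
We begin with two lemmas.

**Lemma 1.** *The following are equivalent: Assumption 2; $\mathcal R=\mathcal H$; $m\mathcal R\subset\mathcal R$.*

*Proof.* A function $g\in\mathcal H$ is orthogonal to every $S\varphi$ exactly when $\int f(u|w)g(w)\,dw=0$ almost everywhere. This gives the first equivalence. If $\mathcal R=\mathcal H$, then clearly $m\mathcal R\subset\mathcal R$. Conversely, if $m\mathcal R\subset\mathcal R$, then $\mathcal R$ contains all polynomials in $m$, because $1\in\mathcal R$. These are dense in $\mathcal H$, because $m$ is bounded. ∎

**Lemma 2.** *Suppose $f$ and $\tilde f$ give the same distribution of two ranks. Then there is a linear isometry $J$ of $\mathcal R$ onto $\tilde{\mathcal R}$ with $JS\varphi=\tilde S\varphi$. In particular, $J1=1$. Its adjoint $J^*:L^2\to\mathcal R$ satisfies, for each $\zeta\in L^2$,*
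$$
\int(J^*\zeta)(w)f(u|w)\,dw=\int\zeta(w)\tilde f(u|w)\,dw\quad\text{for almost every }u. \tag{A.2}
$$
*If the distributions of three ranks also agree, then for $g,h\in\mathcal R$ and bounded $\varphi$,*
$$
\int(Jg)(Jh)\,\tilde S\varphi\,dw=\int gh\,S\varphi\,dw. \tag{A.3}
$$

*Proof.* By (A.1), $\langle S\varphi,S\psi\rangle=\langle\tilde S\varphi,\tilde S\psi\rangle$. So $J$ is well defined and isometric on the range of $S$, and it extends to the closure. The identity $\langle J^*\zeta,S\varphi\rangle=\langle\zeta,\tilde S\varphi\rangle$ for all $\varphi$ gives (A.2). For $g,h$ in the range of $S$, (A.3) follows from (A.1). Both sides are continuous in $(g,h)$, since $S\varphi$ and $\tilde S\varphi$ are bounded. ∎

We turn to the theorem. By Lemma 1, $\mathcal R=\mathcal H$. Let $\tilde E$ be the orthogonal projection on $\tilde{\mathcal R}$. Taking $\varphi=\mathrm{id}$ in (A.3) gives $\langle\tilde mJg,Jh\rangle=\langle J(mg),Jh\rangle$ for all $g,h\in\mathcal H$. That is,
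$$
J(mg)=\tilde E(\tilde mJg),\qquad g\in\mathcal H. \tag{A.4}
$$

**Part (i).** The competitor is complete, so $\tilde E$ can be dropped from (A.4). By induction, $J(m^j)=\tilde m^j$ for all $j\ge0$. Taking inner products with $1$ shows that $m(W)$ and $\tilde m(W)$ have the same moments, and hence the same distribution. Both functions are nondecreasing, so $m=\tilde m$.

It follows that $J$ fixes all polynomials in $m$, so $J$ is the identity. Thus $S\varphi=\tilde S\varphi$ for every $\varphi$, which means $f=\tilde f$.

**Part (ii).** By (A.1) and (A.4),
$$
\|\tilde m\tilde S\varphi\|^2=\mathbb E\,\varphi(U_1)\varphi(U_2)U_3U_4=\|mS\varphi\|^2=\|J(mS\varphi)\|^2=\|\tilde E(\tilde m\tilde S\varphi)\|^2.
$$
A vector whose norm is preserved by $\tilde E$ lies in $\tilde{\mathcal R}$. So $\tilde m\tilde S\varphi\in\tilde{\mathcal R}$ for all $\varphi$, and by continuity $\tilde m\tilde{\mathcal R}\subset\tilde{\mathcal R}$. By Lemma 1 the competitor is complete, and part (i) applies. ∎

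### A.3 Proof of Theorem 2

Let $(\tilde f,\tilde v)$ be observationally equivalent to $(f,v)$, and complete if $M=3$. By Theorem 1, $\tilde f=f$, so the two structures share $m$, $k$ and $A$. They also share $Q$ and $q$ almost everywhere. Subtracting the two versions of (1) gives $\int k(u,w)(v-\tilde v)(w)\,dw=0$ for almost every $u$. Since $v-\tilde v$ is an integrable function of $m$, Assumption 3 gives $\tilde v=v$. ∎

### A.4 Proof of Theorem 3

We need one uniqueness lemma for each of cases (b) and (c). The first is a perturbed form of a classical fact about Laplace transforms, familiar from proofs of Titchmarsh's convolution theorem.

**Lemma 3.** *Let $\gamma$ be a finite signed measure with compact support, and let $|r(x,\theta)|\le Ce^{-\varepsilon x}$ for large $x$. Suppose that*
$$
\int e^{\theta x}\big(1+r(x,\theta)\big)\gamma(d\theta)=O(e^{sx})
$$
*as $x\to\infty$ outside a null set. Then $\gamma$ vanishes on $(s,\infty)$.*

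*Proof.* Suppose that $s^*=\max\operatorname{supp}\gamma>s$, and put $t=\max(s,s^*-\varepsilon)<s^*$. The term involving $r$ is $O(e^{tx})$, and so is the integral of $e^{\theta x}$ over $\theta\le t$. Hence the entire function
$$
\Lambda(z)=\int_{(t,s^*]}e^{(\theta-t)z}\gamma(d\theta)
$$
is bounded on the positive real axis, first outside a null set and then everywhere by continuity.

This function is of exponential type and is bounded on $\{\operatorname{Re}z\le0\}$. The Phragmén–Lindelöf principle, applied in the two right quadrants, shows that $\Lambda$ is bounded. By Liouville's theorem it is constant. Since $\Lambda(x)\to0$ as $x\to-\infty$, we get $\Lambda=0$. By uniqueness of Fourier transforms, $\gamma$ vanishes on $(t,s^*]$. This contradicts the definition of $s^*$. ∎

**Lemma 4.** *Let $\kappa\ge0$ satisfy the MLRP inequality on $\mathbb R\times\Theta$, vanish for $x>\theta$, and be continuous and positive on a strip $\{\theta-\delta\le x\le\theta\}$. Let $\gamma$ be a finite signed measure on $\Theta$ with $\int\kappa(x,\theta)\gamma(d\theta)=0$ for almost every $x>s$. Then $\gamma$ vanishes on $(s,\infty)$.*

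*Proof.* Suppose that $s^*=\max\operatorname{supp}\gamma>s$. Take $x_0<s^*$ with $x_0>\max(s,s^*-\delta)$. For $\theta\in\Theta$ and $x_0\le x\le\theta\le s^*$, define
$$
\bar\kappa(x,\theta)=\frac{\kappa(x,\theta)\,\kappa(x_0,s^*)}{\kappa(x_0,\theta)\,\kappa(x,s^*)}.
$$
Then $\bar\kappa(x_0,\theta)=1$, and $\bar\kappa$ is nonincreasing in $x$ by MLRP. By continuity, we can take $x_0$ so close to $s^*$ that $\bar\kappa\ge3/4$.

For $\theta>x_0$, the function $x\mapsto\bar\kappa(x,\theta)1\{x<\theta\}$ is then the survival function of a probability measure $\nu_\theta$ on $(x_0,\theta]$. This measure has an atom of mass at least $3/4$ at $\theta$, so $\|\nu_\theta-\delta_\theta\|\le1/2$, where $\delta_\theta$ is the point mass.

Let $\gamma'$ be the restriction of $\kappa(x_0,\theta)\gamma(d\theta)$ to $(x_0,s^*]$. The hypothesis says that the survival function of $\int\nu_\theta\,\gamma'(d\theta)$ vanishes almost everywhere on $(x_0,s^*)$. By right continuity this measure is zero. Therefore
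$$
\|\gamma'\|=\Big\|\int(\delta_\theta-\nu_\theta)\,\gamma'(d\theta)\Big\|\le\tfrac12\|\gamma'\|.
$$
So $\gamma$ vanishes on $(x_0,s^*]$, which contradicts the definition of $s^*$. ∎

We now prove the theorem. Let $p_X$ be the marginal density of the signal. At the rank $u$ of $x$, we have $f(u|w)=p(x|\theta(w))/p_X(x)$. Where $p_X(x)=0$, we have $p(x|\theta(w))=0$ for almost every $w$. The integral conditions in Assumptions 2 and 3 can thus be written with $p$ and $P$ in place of $f$ and $F$, for Lebesgue almost every $x$.

**Assumptions 2 and 3.** Every function of $m$ is a function of $\theta$. Let $g$ be any integrable function of $\theta(w)$, and let $\gamma$ be the image of $g(w)\,dw$ under $\theta$. Then $\gamma=0$ implies $g=0$. It suffices to show that
$$
\int\kappa(x,\theta)\gamma(d\theta)=0\ \text{ for almost every }x\quad\Longrightarrow\quad\gamma=0,
$$
both for $\kappa=p$ and for $\kappa=p^2P^{M-2}$.

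In case (a), the integral is the convolution $\kappa_0*\gamma$, where $\kappa_0=\rho$ or $\kappa_0=\rho^2R^{M-2}$ and $R$ is the CDF of $\rho$. A log-concave density is bounded and has exponential tails. So the Fourier transform $\hat\kappa_0$ is analytic in a strip around the real axis. Since $\hat\kappa_0(0)>0$, its real zeros are isolated. From $\hat\kappa_0\hat\gamma=0$ and the continuity of $\hat\gamma$, we get $\gamma=0$.

In case (b), apply Lemma 3 to $c\gamma$, with $s$ below the range of $\theta$. For the second kernel, note that
$$
p^2P^{M-2}=a(x)^2c(\theta)^2e^{2\theta x}\big(1+O(e^{-\varepsilon x})\big),
$$
and apply Lemma 3 to $c^2\gamma$ in the variable $2x$.

In case (c), integrating the MLRP inequality for $p$ shows that $P$ satisfies it too, and hence so does $p^2P^{M-2}$. Moreover, $P(x|\theta)=1-\int_x^\theta p(t|\theta)\,dt$ is continuous and positive on $\{\theta-\delta/2\le x\le\theta\}$. Lemma 4, with $s$ below $\Theta$, applies to both kernels.

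Assumptions 2 and 3 therefore hold, and Theorem 2 applies. The argument also shows that $\mathcal R=\mathcal H$ is the space of all square-integrable functions of $\theta$.

**Three bidders in cases (b) and (c).** Let $\tilde f$ give the same distribution of three ranks as $f$. By Theorem 2, it is enough to show that the competitor is complete.

Fix $s$, and put $g_s=1\{\theta(w)\le s\}$ and $h_s=Jg_s$. We claim that $h_s$ is an indicator function. By (A.3) with $g=h=g_s$,
$$
\int h_s(w)^2\tilde f(u|w)\,dw=\int g_s(w)f(u|w)\,dw\quad\text{for almost every }u.
$$
For $t>0$, let $\zeta=\operatorname{sign}(1-h_s)1\{|h_s|>t\}$, so that $|\zeta|\le h_s^2/t^2$. By (A.2) and the last display, for almost every $x$,
$$
\Big|\int(J^*\zeta)(w)\,p(x|\theta(w))\,dw\Big|\le t^{-2}\int g_s(w)\,p(x|\theta(w))\,dw.
$$
In case (b), the right side is $a(x)\,O(e^{sx})$. In case (c), it is zero for $x>s$. By Lemma 3 or Lemma 4, $J^*\zeta$ vanishes on $\{\theta>s\}$. Hence
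$$
0=\langle J^*\zeta,1-g_s\rangle=\langle\zeta,1-h_s\rangle=\int|1-h_s|\,1\{|h_s|>t\}\,dw.
$$
Since $t$ is arbitrary, $h_s\in\{0,1\}$ almost everywhere, as claimed.

For $s<s'$, the isometry gives $\langle h_s,h_{s'}\rangle=\|h_s\|^2$. For indicators this means $h_sh_{s'}=h_s$. The functions $g_s$ span a dense subspace of $\mathcal H$, so the functions $h_s$ span a dense subspace of $\tilde{\mathcal R}$. It follows that $h_s\tilde{\mathcal R}\subset\tilde{\mathcal R}$ for every $s$.

Since $\tilde m\in\tilde{\mathcal R}$, we get $\tilde mh_s\in\tilde{\mathcal R}$ for every $s$. As $\tilde m$ is bounded, $\tilde m\tilde{\mathcal R}\subset\tilde{\mathcal R}$. By Lemma 1, the competitor is complete. ∎

### A.5 Proof of Theorem 4

For $p\in\mathcal P$, write $p_x=p(x|\cdot)$ and $\kappa_M=p^2P^{M-2}$. The following lemma defines $\mathcal P_0$. Its last property is used in Appendix B.

**Lemma 5.** *There is a dense $G_\delta$ set $\mathcal P_0\subset\mathcal P$ on which the following hold for all finite signed measures $\gamma$ on $[0,1]$, all bounded self-adjoint operators $D$ on $L^2[0,1]$, and all distinct $M,M'\ge2$.*

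1. *If $\int p(x|w)\gamma(dw)=0$ for all $x$, then $\gamma=0$.*
2. *If $\int\kappa_M(x,w)\gamma(dw)=0$ for all $x$, then $\gamma=0$.*
3. *If $\langle p_x,Dp_x\rangle=0$ for all $x$, then $D=0$.*
4. *If $\int\kappa_M\,d\gamma\int\kappa_{M'}\,dw=\int\kappa_{M'}\,d\gamma\int\kappa_M\,dw$ for all $x$, then $\gamma$ is a multiple of Lebesgue measure.*

*Proof.* The set $\mathcal P$ is open in a closed affine subspace of $C^d$, so it is a Baire space. Fix one of the four properties, together with $M$ and $M'$. Call $\gamma$, or $D$, *null for $p$* if it has norm at most one and satisfies the hypothesis of that property.

Let $e$ range over polynomials with rational coefficients. We require $e>0$ on $[0,1]$ for properties 1 and 2, and $\int e\,dw=0$ for property 4. Put $\ell_e(\gamma)=\int e\,d\gamma$ and $\ell_e(D)=\langle e,De\rangle$. By the Weierstrass theorem, and polarization for property 3, the conclusion follows if all the $\ell_e$ vanish. By Baire's theorem, it therefore suffices to show that each set
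$$
O_{e,j}=\{p\in\mathcal P:\ |\ell_e|<1/j\text{ at every element null for }p\}
$$
is open and dense.

*Openness.* The unit ball of measures is sequentially compact in the weak-star topology. The unit ball of self-adjoint operators is sequentially compact in the weak operator topology. Suppose $p_i\to p$ with $p_i\notin O_{e,j}$. Choose elements null for $p_i$ with $|\ell_e|\ge1/j$, and pass to a convergent subsequence. Since $p_i\to p$ uniformly, the limit is null for $p$ and has $|\ell_e|\ge1/j$. Thus $p\notin O_{e,j}$.

*Density.* Polynomials are dense in $C^d$. Subtracting $\int_0^1p_0\,dx-1$ from a polynomial $p_0$ restores the normalization, so polynomials are dense in $\mathcal P$. Take a polynomial $p_0\in\mathcal P$, an integer $N$ above its degree, and a smooth function $b$. For small $\eta>0$,
$$
p(x|w)=p_0(x|w)+\eta\Big(x^N-\frac1{N+1}\Big)b(w)
$$
lies in $\mathcal P$, and it tends to $p_0$ as $\eta\to0$.

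Both $p$ and $\kappa_M$ are polynomials in $x$. The coefficients of their highest powers are $\eta b$ and $\eta^Mb^M/(N+1)^{M-2}$. Each of the four hypotheses is thus a polynomial identity in $x$. Its highest coefficient gives, respectively,
$$
\int b\,d\gamma=0,\qquad\int b^Md\gamma=0,\qquad\langle b,Db\rangle=0,\qquad\int\Big(\frac{b^M}{\int b^Mdw}-\frac{b^{M'}}{\int b^{M'}dw}\Big)d\gamma=0,
$$
where $b>0$ in the last case.

For the first three properties, choose $b=e$, $b=e^{1/M}$ and $b=e$. Then $\ell_e=0$ at every null element. For the fourth, choose $b=1+te$. The last integrand is then $t(M-M')e+O(t^2)$, uniformly in $w$. So $|\ell_e(\gamma)|<1/j$ once $t>0$ is small enough, where the choice of $t$ depends only on $e,j,M,M'$. In each case $p\in O_{e,j}$ for all small $\eta$. ∎

Let $p\in\mathcal P_0$. The integrals in properties 1 and 2 are continuous in $x$, so these properties imply Assumptions 2 and 3. Parts (i) and (ii) now follow from Theorem 2.

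For part (iii), let $M=2$ and let $(\tilde f,\tilde v)$ be a complete, observationally equivalent structure with bounded $\tilde v$. Here $\mathcal R=L^2$ and $\tilde{\mathcal R}=\tilde{\mathcal H}$. Write $f_u=f(u|\cdot)$ and $F_u=F(u|\cdot)$.

By Assumption 1.3, $\tilde f_u\in L^2$ for almost every $u$. Applying (A.2) to a countable dense set of functions $\zeta$ gives $\tilde f_u=Jf_u$ for almost every $u$. Also $\tilde F_u=JF_u$, because $F_u=S1_{[0,u]}$. For $M=2$, equation (1) reads
$$
\langle f_u,vf_u\rangle=Q(u)\|f_u\|^2+q(u)\langle f_u,F_u\rangle,
$$
and its right side is the same for both structures.

Define the bounded self-adjoint operator $Dg=J^*(\tilde vJg)-vg$. We have shown that $\langle f_u,Df_u\rangle=0$ for almost every $u$. By continuity, $\langle p_x,Dp_x\rangle=0$ for all $x$, and property 3 gives $D=0$.

Since $\tilde vJg\in\tilde{\mathcal H}$ and $JJ^*$ is the identity on $\tilde{\mathcal H}$, it follows that $\tilde vJg=J(vg)$. Hence $J(v^j)=\tilde v^j$ for all $j$. As in the proof of Theorem 1(i), this gives $\tilde v=v$. Polynomials in the strictly increasing function $v$ are dense in $L^2$, so $J$ is the identity and $\tilde f=f$. ∎

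### A.6 Proof of Theorem 5

Take three equally likely states and signals in $(0,1)$. Define
$$
G_1(x)=x,\qquad G_2(x)=c\int_0^x\sqrt{1+t^2/M}\,dt,\qquad G_3(x)=x^2,
$$
where $c<1$ makes $G_2(1)=1$. In state $j$, let the signal have CDF $P_j=G_j^{2/M}$ and density $p_j$.

**Strict MLRP.** The elasticity of $p_j$ is
$$
e_j(x)=\frac{xp_j'}{p_j}=\frac{xG_j''}{G_j'}-\Big(1-\frac2M\Big)\frac{xG_j'}{G_j}.
$$
Hence $e_3-e_1=2/M$ and $e_2-e_1=\alpha-(1-2/M)\sigma$, where
$$
\alpha(x)=\frac{x^2}{M+x^2},\qquad\sigma(x)=\frac{xG_2'(x)}{G_2(x)}-1=\frac{\int_0^x\alpha(t)G_2'(t)\,dt}{G_2(x)}.
$$
Since $\alpha$ is increasing, $0<\sigma<\alpha<1/M$. Therefore $e_1<e_2<e_3$, which gives strict MLRP. The rank density is at most $3$, so Assumption 1.3 holds.

**Completeness.** As $x\to0$,
$$
P_2/P_1=c^{2/M}\Big(1+\frac{x^2}{3M^2}+O(x^4)\Big),\qquad P_3/P_1=x^{2/M}.
$$
The exponents $0$, $2/M$ and $2$ are distinct. So $P_1,P_2,P_3$ are linearly independent, which is Assumption 2.

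**Equivalent values.** The tie kernel is $\kappa_j=p_j^2P_j^{M-2}=(2G_j'/M)^2$. Therefore
$$
\kappa_2=c^2\kappa_1+\frac{c^2}{4M}\kappa_3.
$$
Let $g=(c^2,-1,c^2/(4M))$, so that $\sum_jg_j\kappa_j=0$. The value vectors $(1,2,3)$ and $(1,2,3)+g/4$ are both strictly increasing. They give the same $A$ and the same strictly increasing $\xi$, and hence the same equilibrium (2).

By Jensen's inequality,
$$
\frac1c=\int_0^1\sqrt{1+t^2/M}\,dt>\sqrt{1+\frac1{4M}}.
$$
So $\sum_jg_j<0$, and the expected values differ. Revenue is the same and the object is always sold, so the bidder's surplus differs too. ∎

## B Identification of private components, proofs

### B.1 Proof of Theorem 6

Let $(\tilde f,\tilde y)$ generate the same bids as $(f,y)$ for every $M\in\mathcal M$.

**Part (i).** The proof of Theorem 1 involves only ranks, so the size that is at least four gives $\tilde f=f$. Let $g=v-\tilde v$. For each of the two sizes, subtracting the two versions of (3) gives
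$$
\frac{\int k_M(u,w)g(w)\,dw}{\int k_M(u,w)\,dw}=\tilde\pi(u)-\pi(u)\quad\text{for almost every }u.
$$
The right side does not depend on $M$. By continuity, the measure $g(w)\,dw$ satisfies the hypothesis of property 4 in Lemma 5. So $g$ is constant, and $\tilde\pi-\pi$ equals the same constant. Thus $\tilde y=y$.

**Part (ii).** We use Müntz's theorem in the following form (Borwein and Erdélyi, 1995, Section 4.2). If $0<a<b$ and $\Lambda$ is a set of nonnegative integers, then the powers $\{s^\lambda:\lambda\in\Lambda\}$ span a dense subspace of $C[a,b]$ if and only if $\sum_{\lambda\in\Lambda\setminus\{0\}}1/\lambda=\infty$.

The rank density $f$ itself belongs to $\mathcal P$. The score $\partial_w\log f(u|w)$ is strictly increasing in $u$ and has conditional mean zero. Hence
$$
\partial_wF(u|w)=\int_0^u\big(\partial_w\log f(t|w)\big)f(t|w)\,dt<0,\qquad0<u<1.
$$

*Sufficiency.* If the sum diverges, then $\mathcal M$ is unbounded. By (A.1), $\int m^jS\varphi\,dw=\int\tilde m^j\tilde S\varphi\,dw$ for all $j$ and all bounded $\varphi$. Taking $\varphi=1$ gives $\tilde m=m$. Then $S\varphi-\tilde S\varphi$ is orthogonal to all polynomials in $m$, so $\tilde f=f$.

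Now (3) gives, for almost every $u$,
$$
\int(y-\tilde y)(w,u)\,f(u|w)^2F(u|w)^{M-2}dw=0,\qquad M\in\mathcal M.
$$
Fix such a $u$. The map $w\mapsto F(u|w)$ is a homeomorphism onto a compact subinterval of $(0,1)$. The image of $(y-\tilde y)f^2\,dw$ under this map annihilates $s^{M-2}$ for every $M\in\mathcal M$. By Müntz's theorem it is zero, so $\tilde y=y$.

*Necessity.* Suppose the sum is finite. Choose nondegenerate compact intervals $I\subset(0,1)$ and $[a,b]$ such that $F(u|1)<a<b<F(u|0)$ for all $u\in I$. By Müntz's theorem and the Hahn–Banach theorem, some nonzero signed measure $\nu$ on a compact subinterval of $(a,b)$ annihilates $s^{M-2}$ for every $M\in\mathcal M$.

Let $\chi_0$ be a smooth probability density concentrated near $1$, and put
$$
\psi(s)=\int\chi_0(s/t)\,t^{-1}\nu(dt).
$$
If $\chi_0$ is concentrated enough, then $\psi$ is smooth, nonzero and supported in $[a,b]$. Moreover,
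$$
\int\psi(s)s^{M-2}ds=\int t^{M-2}\nu(dt)\int\chi_0(z)z^{M-2}dz=0,\qquad M\in\mathcal M.
$$
Take a nonzero smooth function $\chi$ supported in $I$, and define
$$
g(w,u)=\frac{\chi(u)\,\psi(F(u|w))\,\partial_wF(u|w)}{f(u|w)^2}.
$$
This is a nonzero $C^1$ function. The substitution $s=F(u|w)$ gives
$$
\int k_M(u,w)g(w,u)\,dw=-\chi(u)\int\psi(s)s^{M-2}ds=0,\qquad M\in\mathcal M.
$$
For small $\lambda\ne0$, the payoff $y+\lambda g$ has positive partial derivatives. It leaves the right side of (3) unchanged. It therefore has the same equilibrium (2) as $y$ for every $M\in\mathcal M$. ∎
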